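\documentclass[11pt,onecolumn]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Dbar}{\overline{D}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Exponential Failure of the Direct Sum Property\\
in Deterministic Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The direct sum problem asks whether many instances of a communication
task can be solved at a much lower price per instance than one. We
give a partial Boolean function of two $n$-bit inputs whose
deterministic complexity $D$ and amortized complexity $\Dbar$ satisfy
\[
D \ge n, \qquad \Dbar \le 3\log(n+1).
\]
In fact, $o(n/\log^2 n)$ instances cost asymptotically no more than a
single one. An exponential gap also occurs for a total function: the
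Exactly-$N$ problem for three players with numbers on their foreheads,
known to require $n^{\Omega(1)}$ bits, has amortized complexity
$O(\log n)$. The counterexamples previously known to us save only
$O(\log n)$ bits per instance or a constant factor. Both protocols
adapt the hash-and-forward scheme of Cover and Kim to the worst case,
with a short count taking the place of typicality. The problem for
total functions of two players remains open.
\end{abstract}

\section{Introduction with Two Counters}
\label{sec:intro}

Alice and Bob hold readings $x$ and $y$ of an $n$-bit counter. They
want to find out, with no chance of error, whether the readings agree.
Now give them $\ell$ such pairs and ask for all $\ell$ answers. Does
the number of bits exchanged per pair go down? We look at three
kinds of prior knowledge about the readings.

If nothing is known, then the $2^{n\ell}$ inputs in which every pair
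agrees must all lead to different conversations. So $\ell$ pairs cost
at least $n\ell$ bits, and there is no real discount for quantity.

If it is known that $x-y\in\{0,1\}$, then the parity of $x$ decides the
matter. One pair is already cheap.

The case that interests us lies in between. Alice read the counter
after Bob did, so that $x\ge y$, but the lag is arbitrary. For one pair
this knowledge is worthless, and $n$ bits are still needed. Yet for
many pairs, about $3\log n$ bits per pair are enough. (Logarithms are
to base~2.) A task that takes a thousand bits by itself takes thirty in
bulk.

The saving comes from an idea of Cover and Kim~\cite{CK}. In their
relay channel, the receiver has a list of candidate messages, and from
each candidate and its own observation it can compute what the relay
must have seen. The relay therefore just sends a hash of what it saw,
and the receiver tests the candidates against it. The hash has to be
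long enough for the list, but the relay need not know what is on the
list. There the list is short because of typicality. We are in the
worst case and have no typical set, so we need another reason for a
short list.

Consider the leading bits of the $\ell$ pairs. They form a column $u$
held by Alice and a column $v$ held by Bob. Since $x\ge y$ in every
pair, all disagreements have the same sign, and none can cancel
another. Hence the difference of the weights of $u$ and $v$, which
costs only $O(\log\ell)$ bits to learn, is exactly the number $k$ of
disagreements. Bob now has a list of $\binom{\ell}{k}$ candidates for
$u-v$. Each candidate determines Alice's column, so a hash of that
column singles out the right one.

The $k$ pairs found in this way are unequal and can be put away. The
others agree in the leading bit, so the same argument applies to their
second bits, and so on. Each pair is put away at most once. Apart from
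the counts, the players pay only for saying at which of the $n$
positions this happens, and that is $O(\log n)$ bits per pair.

What the argument needs is a quantity, here $x-y$, that is never
negative and is a sum of terms known to individual players. With two
players it comes from a promise. With three players whose views
overlap, a square will do, and no promise is needed.

\section{Main Result}
\label{sec:main}

A deterministic \emph{protocol} is a binary tree. At each internal node
a designated player announces a bit, which is a function of what that
player sees. Each leaf is labeled with an output, and the cost is the
depth of the tree. We write $D(f)$ for the least cost of a protocol
that computes $f$ correctly on its whole domain.

For two players, $f$ is defined on a set
$S\subseteq\mathcal{X}\times\mathcal{Y}$. Alice sees $x$ and Bob sees
$y$. The function is \emph{total} if $S=\mathcal{X}\times\mathcal{Y}$,
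and otherwise \emph{partial}, with \emph{promise} $S$. For $k\ge3$
players we use the \emph{number-on-the-forehead} model~\cite{CFL}, in
which $f$ has $k$ arguments and player $p$ sees all of them except the
$p$th. Our functions in this model are always total.

Let $f^\ell$ be the function that takes $\ell$ inputs from the domain
of $f$ and returns all $\ell$ values. The \emph{amortized complexity}
is
\[
\Dbar(f)=\lim_{\ell\to\infty}\frac{D(f^\ell)}{\ell},
\]
where the limit exists by subadditivity.

The direct sum problem~\cite{KRW,FKNN} asks how far $\Dbar(f)$ can
fall below $D(f)$. For $n$-bit inputs, savings of order $\log n$ and
savings by a constant factor are known to occur. The question left is
whether anything more is possible, that is, whether
\begin{equation}
\label{eq:ds}
D(f)=O\bigl(\Dbar(f)+\log n\bigr).
\end{equation}
For total functions of two players, Feder, Kushilevitz, Naor, and
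Nisan~\cite{FKNN} proved the weaker bound
\begin{equation}
\label{eq:fknn}
D(f)=O\bigl((\Dbar(f)+\log n)^2\bigr).
\end{equation}

Our first theorem refutes \eqref{eq:ds} for partial functions. Since
$D(f)\le n+1$ always, it does so by the largest possible margin.

\begin{theorem}
\label{thm:two}
For integers $0\le y\le x<2^n$, let $f_n(x,y)$ be $1$ if $x=y$ and $0$
otherwise. Then
\[
D(f_n)\ge n, \qquad \Dbar(f_n)\le 3\log(n+1).
\]
Moreover, for all $n,\ell\ge2$,
\begin{equation}
\label{eq:two}
D(f_n^\ell)\le n+3\ell\log(n+1)+O\bigl(\sqrt{n\ell}\,\log\ell\bigr).
\end{equation}
In particular, $D(f_n^\ell)=(1+o(1))\,D(f_n)$ whenever
$\ell=o(n/\log^2 n)$.
\end{theorem}

The lower bound takes one line. If $(x,x)$ and $(y,y)$ with $x>y$
reached the same leaf, then so would the legal input $(x,y)$, which has
a different answer. So there are at least $2^n$ leaves.

Our second theorem refutes \eqref{eq:ds} for total functions of three
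players. The counterexample is the Exactly-$N$ problem, with which
Chandra, Furst, and Lipton~\cite{CFL} introduced the model.

\begin{theorem}
\label{thm:three}
Let $N=2^n-1$. For $x,y,z\in\{0,\ldots,N\}$ written on three foreheads,
let $g_n(x,y,z)$ be $1$ if $x+y+z=N$ and $0$ otherwise. Then
\[
D(g_n)\ge n^{\Omega(1)}, \qquad \Dbar(g_n)=O(\log n).
\]
Moreover, for all $n,\ell\ge2$,
\begin{equation}
\label{eq:three}
D(g_n^\ell)=O\bigl(\ell\log n+\sqrt{n\ell\log\ell}\,\bigr).
\end{equation}
\end{theorem}

Here the lower bound is due to Jaber, Liu, Lovett, Ostuni, and
Sawhney~\cite{JLLOS}. Our contribution is the upper bound. In both
theorems the gap is exponential, so \eqref{eq:fknn} fails in these two
settings as well, with any exponent in place of $2$.

The amortized bounds are proved in Sections~\ref{sec:first}
and~\ref{sec:second}, and the refinements \eqref{eq:two} and
\eqref{eq:three} in Section~\ref{sec:few}. Section~\ref{sec:many}
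treats larger numbers of players.

\section{Proof of Achievability (Count, Hash, and Forward)}
\label{sec:first}

We use random binning in a linear form, with enough bins to rule out
every collision.

\begin{lemma}
\label{lem:hash}
Let $V\subset\Z^m$ be finite, and let $P>|V|^2$ be a prime such that
distinct members of $V$ remain distinct modulo $P$. Then there is a
$t\in\Z_P^m$ for which $h(v)=t\cdot v \bmod P$ is one-to-one on $V$.
\end{lemma}

\begin{proof}
For uniformly random $t$, two given members of $V$ collide with
probability $1/P$. The expected number of collisions is
$\binom{|V|}{2}/P<1$.
\end{proof}

The players agree on these hash functions in advance, so the protocols
below use no randomness. We now describe the protocol for $f_n^\ell$.

\emph{Choice of hash functions.} For $0\le k\le m\le\ell$, let
$V_{m,k}$ be the set of binary vectors of length $m$ and weight $k$. By
Bertrand's postulate there is a prime $P$ with
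$|V_{m,k}|^2<P\le2|V_{m,k}|^2$. Let $h_{m,k}$ be the function given by
Lemma~\ref{lem:hash}.

The protocol has $n$ steps, one for each bit position, beginning with
the most significant. Both players keep a set $I$ of \emph{active}
instances, which at first contains all $\ell$. At the start of a step,
$I$ consists of the instances $i$ for which $x_i$ and $y_i$ agree in
all earlier positions. Let $m=|I|$, and let $u,v\in\{0,1\}^I$ be the
bits of Alice and Bob in the current position. Since $x_i\ge y_i$, we
have $u_i\ge v_i$ for every $i\in I$. Thus $e=u-v$ is a binary vector.

\emph{Counting.} Alice sends the weight of $u$. Bob subtracts the
weight of $v$ and sends back the result $k$. Both now know that
$e\in V_{m,k}$.

\emph{Hashing.} Alice sends $h_{m,k}(u)$. For each candidate
$e'\in V_{m,k}$, Bob checks whether $h_{m,k}(v+e')$ equals the value
received. By linearity this says that $h_{m,k}(e')=h_{m,k}(e)$, so only
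$e'=e$ passes.

\emph{Forwarding.} Bob sends the index of $e$ in $V_{m,k}$. The $k$
instances with $e_i=1$ get the answer $0$ and are removed from $I$.

After the last step, the instances still active agree in every position
and get the answer $1$.

\emph{Analysis of the cost.} The two counts take at most
$2\log(\ell+1)+2$ bits, the hash at most $2\log\binom mk+2$ bits, and
the index at most $\log\binom mk+1$ bits. So a step costs at most
\begin{equation}
\label{eq:step}
3\log\binom mk+2\log(\ell+1)+5 .
\end{equation}
Let $m_j$ and $k_j$ be the values in step $j$, so that $m_1=\ell$ and
$m_{j+1}=m_j-k_j$. The product of the binomial coefficients counts the
ways to divide $\ell$ objects among $n+1$ classes of prescribed sizes.
Therefore
\begin{equation}
\label{eq:multinomial}
\prod_{j=1}^n\binom{m_j}{k_j}\le(n+1)^\ell .
\end{equation}
Summing \eqref{eq:step} over the steps gives
\[
D(f_n^\ell)\le3\ell\log(n+1)+n\bigl(2\log(\ell+1)+5\bigr),
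\]
and hence $\Dbar(f_n)\le3\log(n+1)$. \qed

\section{Related Work}
\label{sec:related}

The direct sum problem for communication was raised by Karchmer, Raz,
and Wigderson~\cite{KRW} in connection with circuit depth, and was
studied in its own right in~\cite{FKNN}. See also the book of
Kushilevitz and Nisan~\cite{KN}. We recall the classical
counterexample, which is closely related to Orlitsky's work on
interactive communication~\cite{Orlitsky,NOS}.

\begin{theorem}[\cite{FKNN}]
\label{thm:fknn}
There are partial Boolean functions $r_n$ of two $O(n)$-bit inputs with
$D(r_n)=\Theta(\log n)$ and $\Dbar(r_n)=O(1)$.
\end{theorem}

That protocol also hashes. One player knows two candidates for the
other's input and chooses a hash function that separates them. Naming
the function costs about $\log n$ bits, and many instances can share
this expense. The saving is thus limited to the length of the name. In
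our protocol nobody chooses a hash function. The expense being shared
is that of confirming that nothing has been overlooked, and it can be
as large as the input.

For total functions of two players, Mackenzie and Saffidine~\cite{MS}
obtained $\Dbar\le(1-\epsilon)D$ for a small constant $\epsilon>0$.
Like Theorem~\ref{thm:fknn}, this is consistent with \eqref{eq:ds}. We
know of no earlier violation of \eqref{eq:ds} for two players or for
three. Direct sum theorems are known to fail for zero-error average
communication~\cite{KMSY} and for distributional communication with
error~\cite{GKR}, but those results depend on an input distribution.
For numbers on the forehead, product theorems have been proved in
restricted forms and for particular lower bound methods~\cite{BPSW,VW}.

Several of our ingredients are old. That a count detects any pattern
of one-directional errors is the principle of Berger's
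code~\cite{Berger}. Its counterparts in zero-error information theory
are the Sperner capacity~\cite{GKV} and the Dilworth rate~\cite{ST} of
acyclic directed graphs. The use of a sum of squares for Exactly-$N$
comes from Behrend's construction~\cite{Behrend,CFL}, and the explicit
protocol with carries is described in~\cite{LS}. Christandl, Fawzi, Ta,
and Zuiddam~\cite{CFTZ} use nonnegative additive weights, under the name
of combinatorial degenerations, to construct corner-free sets in
product groups. The search by halving in the next section is familiar
from algorithms for frequent items~\cite{CM}.

In communication terms, the count and the sum of squares give a cheap
test of whether \emph{all} $\ell$ answers are $1$. The direct sum
problem asks for each answer separately, however many of them are $0$.
We get them by working down through the scales, using the count at each
scale to set the length of a hash.

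\section{Three Players and No Promise}
\label{sec:second}

When a number is shared among three players, carries prevent us from
comparing it bit by bit. We round the sums over blocks of instances
instead, so that rounding costs a constant per block and not per
instance.

\begin{lemma}
\label{lem:zero}
Let $\ell,w\ge2$. Suppose that player $p\in\{1,2,3\}$ knows integers
$a^{(p)}_1,\ldots,a^{(p)}_\ell$, and that the sums
$\Phi_i=a^{(1)}_i+a^{(2)}_i+a^{(3)}_i$ satisfy $0\le\Phi_i<2^w$. Then a
deterministic protocol of cost $O(\ell\log w+w\log\ell)$ determines the
set $\{i:\Phi_i=0\}$.
\end{lemma}

\begin{proof}
The protocol runs in stages $j=w-1,w-2,\ldots,0$, and keeps a public
set $I$ of active instances, at first all of them. At the start of
stage $j$ the following will hold:
\begin{equation}
\label{eq:invariant}
\Phi_i>0 \text{ for } i\notin I, \qquad
\Phi_i<6\cdot2^j \text{ for } i\in I .
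\end{equation}
This is true for $j=w-1$. For a set $B$ of instances, write
$\Phi(B)=\sum_{i\in B}\Phi_i$ and
\[
r^{(p)}(B)=\Bigl\lfloor2^{-j}\sum_{i\in B}a^{(p)}_i\Bigr\rfloor,
\qquad r(B)=r^{(1)}(B)+r^{(2)}(B)+r^{(3)}(B).
\]
Player $p$ knows $r^{(p)}(B)$, and
\begin{equation}
\label{eq:round}
2^{-j}\Phi(B)-3<r(B)\le2^{-j}\Phi(B).
\end{equation}
In particular $r(B)\ge-2$.

\emph{Counting.} By \eqref{eq:invariant} and \eqref{eq:round}, we have
$-2\le r(I)<6\ell$. Each player announces $r^{(p)}(I)$ modulo
$6\ell+2$, and this determines $r(I)$. Set $K=r(I)+3$. Then $K\ge1$ and
\begin{equation}
\label{eq:K}
2^{-j}\Phi(I)<K\le2^{-j}\Phi(I)+3 .
\end{equation}
Split $I$, by a fixed rule, into at most $K$ blocks of size at most
$\lceil\ell/K\rceil$. The next two operations form a \emph{pass}, and
passes are repeated until no blocks remain.

\emph{Hashing.} Suppose the current blocks are $B_1,\ldots,B_m$, where
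$m\le2K$. They are disjoint, so by \eqref{eq:round} and \eqref{eq:K}
the numbers $r(B_s)+2$ are nonnegative integers with sum at most
$K+2m\le5K$. Hence the vector $(r(B_s))_{s\le m}$ lies in a public list
$V$ of size
\[
\binom{5K+m}{m}\le2^{7K}.
\]
Take a prime $P$ with $2^{14K}<P<2^{14K+1}$. The entries of members of
$V$ lie in an interval of length $5K<P$, so Lemma~\ref{lem:hash}
supplies a linear hash $h$ that is one-to-one on $V$. Each player
announces the hash of his or her own vector $(r^{(p)}(B_s))_{s\le m}$.
The three values add up, modulo $P$, to the hash of
$(r(B_s))_{s\le m}$, which everyone can therefore identify. This takes
at most $3(14K+1)\le45K$ bits.

\emph{Splitting.} Each block $B$ is treated in one of three ways.
\begin{enumerate}
\item[(a)] If $r(B)\le0$, the block is dropped for the rest of the
stage, and its members stay active. By \eqref{eq:round} and
nonnegativity, each of them has $\Phi_i\le\Phi(B)<3\cdot2^j$.
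\item[(b)] If $r(B)\ge1$ and $B=\{i\}$, then $\Phi_i\ge2^j>0$. The
block is dropped and $i$ is removed from $I$.
\item[(c)] If $r(B)\ge1$ and $|B|>1$, the block is replaced by two
halves, whose sizes differ by at most one.
\end{enumerate}
A block of type (c) has $\Phi(B)\ge2^j$, so by \eqref{eq:K} there are
fewer than $K$ of them. The next pass thus has at most $2K$ blocks, as
required.

Every instance that is active at the end of the stage was dropped under
(a). This gives \eqref{eq:invariant} for $j-1$. In the last stage $j=0$
there is no rounding, so (a) means that $\Phi(B)=0$. The final set $I$
is therefore $\{i:\Phi_i=0\}$.

\emph{Analysis of the cost.} The counts take $O(w\log\ell)$ bits in
all. A stage has at most
$1+\lceil\log\lceil\ell/K\rceil\rceil\le2+\log(1+\ell/K)$ passes, so
its hashes take at most $45\,\psi(K)$ bits, where
\[
\psi(K)=K\bigl(2+\log(1+\ell/K)\bigr).
\]
Let $K_j$ be the value of $K$ in stage $j$. Instance $i$ can be active
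at the start of that stage only if $2^{-j}\Phi_i<6$. Its contributions
to the right side of \eqref{eq:K} are therefore terms of a geometric
series with sum less than $12$. Hence
\[
\sum_{j=0}^{w-1}K_j\le T:=12\ell+3w .
\]
The function $\psi$ is increasing and concave for $K>0$, so
\[
\sum_{j=0}^{w-1}\psi(K_j)\le w\,\psi(T/w)
=T\bigl(2+\log(1+w\ell/T)\bigr).
\]
Since $w\ell/T\le\min\{w,\ell\}$, this is $O(\ell\log w+w\log\ell)$.
\end{proof}

We apply the lemma to Exactly-$N$. With $\bar z=z-N$,
\begin{equation}
\label{eq:square}
(x+y+z-N)^2=(y^2+2y\bar z)+(\bar z^2+2\bar zx)+(x^2+2xy).
\end{equation}
The three terms on the right are known to players $1$, $2$, and $3$
respectively. The left side lies in $[0,2^{2n+2})$ for every input, and
it vanishes exactly when $g_n=1$. Taking $w=2n+2$, we obtain
\[
D(g_n^\ell)=O(\ell\log n+n\log\ell),
\]
and so $\Dbar(g_n)=O(\log n)$.

For the lower bound on one instance, we recall the following. A set
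$A\subseteq G\times G$ is \emph{corner-free} if it contains no three
points $(x,y)$, $(x+d,y)$, $(x,y+d)$ with $d\ne0$.

\begin{theorem}[\cite{JLLOS}]
\label{thm:corners}
There is an absolute constant $c>0$ such that, for every sufficiently
large finite abelian group $G$, every corner-free set
$A\subseteq G\times G$ has $|A|\le|G|^2\,2^{-(\log|G|)^c}$.
\end{theorem}

We include the standard deduction~\cite{CFL}. Given a protocol for
$g_n$ of cost $C$, color each pair $(x,y)$ with $0\le x,y<2^{n-1}$ by
the leaf reached on $(x,y,N-x-y)$. Suppose that $(x,y)$, $(x+d,y)$, and
$(x,y+d)$ have the same color. On the input $(x,y,N-x-y-d)$, each
player sees exactly what he or she sees on one of the three
corresponding inputs. So this input reaches the same leaf, which forces
$d=0$. Each color class is thus corner-free over $\Z$. It is also
corner-free in $G=\Z_{2^n}$, because all coordinates lie in
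$[0,2^{n-1})$. Some class has at least $2^{-C-2}|G|^2$ points, and
Theorem~\ref{thm:corners} gives $C\ge n^c-2$ for large $n$.

\section{Discussion: Promises vs.\ Foreheads}
\label{sec:discuss}

Both protocols rely on the fact that one instance cannot cancel
another in the count. They obtain this fact in different ways, and the
difference marks the limits of the method.

In Theorem~\ref{thm:two} it comes from the promise, and we use the
promise for all $\ell$ instances together. This is the usual meaning of
$f^\ell$ for a partial function, but a stricter one is also in use. One
may allow some instances to break the promise and still demand correct
answers on the rest. Under that rule $f_n$ gives no saving. If two
distinct all-equal inputs reached the same leaf, one of the two crossed
inputs would reach it too and would have an instance with $x_i>y_i$. So
at least $n\ell$ bits are needed.

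In Theorem~\ref{thm:three} no such distinction arises, since every
input is legal. Nonnegativity comes from squaring, and the foreheads
ensure that each cross term in \eqref{eq:square} is seen by someone.

Two players without a promise have neither resource. If
$\alpha(x)+\beta(y)\ge0$ on all of $\mathcal{X}\times\mathcal{Y}$, and
the value zero is attained, then it is attained exactly when $x$
minimizes $\alpha$ and $y$ minimizes $\beta$. Two bits test this
already for a single instance. Our method therefore says nothing about
total functions of two players, where \eqref{eq:fknn} forbids an
exponential gap in any case.

\section{Skip, Count, and Hash}
\label{sec:few}

The protocols so far spend about $n\log\ell$ bits on counting. This is
harmless when $\ell$ is large. For smaller $\ell$ we can do better by
handling several bit positions at a time.

\emph{Proof of \eqref{eq:two}.} Let $b=\lceil\sqrt{n/\ell}\,\rceil$, and
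divide the $n$ positions into $\lceil n/b\rceil$ consecutive windows of
at most $b$ bits. Treat the windows in order, starting with the most
significant. The active instances agree in all earlier windows. So in
each of them, the number formed by Alice's bits in the current window
is at least the number formed by Bob's.

Alice sends the sum of her numbers over the active instances, and Bob
says whether it equals his own sum. If it does, all active instances
agree in this window, and the window is skipped. If it does not, the
players run the steps of Section~\ref{sec:first} on the positions in
the window, and at least one instance is removed.

The sums and replies take at most
\[
n+\lceil n/b\rceil\bigl(\lceil\log\ell\rceil+1\bigr)
=n+O\bigl(\sqrt{n\ell}\,\log\ell\bigr)
\]
bits. At most $\ell$ windows are not skipped, so at most
$\min\{n,\ell b\}\le2\sqrt{n\ell}$ steps are run. Each costs at most
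\eqref{eq:step}, and \eqref{eq:multinomial} still applies, with $k_j=0$
in the skipped positions. This proves \eqref{eq:two}. The last claim of
Theorem~\ref{thm:two} follows because $D(f_n^\ell)\ge D(f_n)\ge n$.
\qed

\medskip
\emph{Proof of \eqref{eq:three}.} Fix an integer $1\le t\le n$, and
write all numbers with $t$ digits in base $q=2^{\lceil n/t\rceil}$. For
each instance, player $1$ computes $x'=N-y-z$ and says whether $x'<0$.
If so, the answer is $0$, and all three shares of the instance are set
to zero and ignored. Otherwise she announces the carries
$c_s\in\{0,1,2\}$ in the addition $x'+y+z=N$. With subscripts now
denoting digits, and $c_0=c_t=0$, they satisfy
\[
x'_s+y_s+z_s+c_s=N_s+qc_{s+1}, \qquad 0\le s<t .
\]
The numbers $e_s=N_s+qc_{s+1}-c_s$ are then public, and
\[
\Phi=\sum_{s=0}^{t-1}(x_s+y_s+z_s-e_s)^2=\sum_{s=0}^{t-1}(x_s-x'_s)^2
\]
splits into three shares as in \eqref{eq:square}. It lies in $[0,tq^2)$
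and vanishes exactly when $x=x'$.

Lemma~\ref{lem:zero} applies with
$w=2\lceil n/t\rceil+\lceil\log t\rceil$. Together with the carries,
the cost is
\[
O\bigl(\ell t+\ell\log n+(n/t)\log\ell\bigr).
\]
The choice $t=\lceil\sqrt{(n\log\ell)/\ell}\,\rceil$ gives
\eqref{eq:three}. \qed

\medskip
For bounded $\ell$, the bound \eqref{eq:three} is the $O(\sqrt n)$
of~\cite{CFL}. The price per instance then falls steadily, and it is
$O(\log n)$ once $\ell\ge n$.

\section{Any Number of Players}
\label{sec:many}

If we give up control of the input length, an extra player can be made
to enforce any promise without being able to help in any other way.
Thus the direct sum property fails for total functions for every
$k\ge3$. As in~\cite{CFL}, the tool is Ramsey theory. We use two
standard facts.
\begin{enumerate}
\item[1)] For every bipartite graph $S$ and every $r$, there is a
bipartite graph $S'$ such that each $r$-coloring of the edges of $S'$
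contains a monochromatic induced copy of $S$, with the two sides
preserved~\cite[Section~9.3]{Diestel}. (The case of $r$ colors follows
from that of two by iteration.)
\item[2)] For all $k,s,r$, there is an $M$ such that each $r$-coloring
of $\{1,\ldots,M\}^k$ is constant on a product of $k$ sets of size
$s$~\cite[Section~5.1]{GRS}.
\end{enumerate}

\begin{theorem}
\label{thm:many}
For every partial Boolean function $f$ of two players and every
$k\ge3$, there is a total Boolean function $F$ of $k$ players with
\[
D(F)\ge D(f), \qquad \Dbar(F)\le\Dbar(f)+3 .
\]
Consequently, for every $k\ge3$ there are total Boolean functions with
$\Dbar=O(1)$ and $D$ arbitrarily large.
\end{theorem}

\begin{proof}
In a protocol of cost less than $D(f)$, the \emph{behavior} of a player
is the list of bits he would announce at all of his nodes. It is
determined by what he sees, and it takes at most $r=2^{2^{D(f)}}$
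values.

First let $k=3$. Regard the promise $S$ as a bipartite graph, and take
$S'$ from fact~1. Player $2$ wears a left vertex $a$ of $S'$, player
$1$ wears a right vertex $b$, and player $3$ wears an induced embedding
$\phi$ of $S$ in $S'$. Call the input \emph{live} if $(a,b)$ is an edge
of $S'$ and $a=\phi(x)$, $b=\phi(y)$ for some $x$ and $y$. Since $\phi$
is induced, we then have $(x,y)\in S$. Define $F=f(x,y)$ on live
inputs, and $F=0$ on the others.

Each of the three conditions for being live is visible to one player,
so three bits per instance identify the live instances. On these,
player $1$ knows $x$ and player $2$ knows $y$, and they run the
protocol for $f$. Hence $D(F^\ell)\le D(f^\ell)+3\ell$.

Suppose that $F$ had a protocol of cost less than $D(f)$. Color each
edge $(a,b)$ of $S'$ by the behavior of player $3$, and fix an
embedding $\phi$ whose edges all have one color. On the inputs that
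come from $S$ through $\phi$, the bits of player $3$ depend only on the
current node. Alice and Bob could then simulate the protocol and
compute $f$ at a cost less than $D(f)$, a contradiction.

Now we pass from a function $F$ of $k$ players, with $D(F)\ge D(f)$, to
a function of $k+1$ players. Let $s$ bound the sizes of the domains of
the arguments of $F$, and take $M$ from fact~2. Player $p\le k$ wears a
pointer $a_p\in\{1,\ldots,M\}$. Player $k+1$ wears $k$ tables
$\tau_1,\ldots,\tau_k$, where $\tau_p$ maps pointers to values of the
$p$th argument of $F$. Let
\[
F'=F\bigl(\tau_1(a_1),\ldots,\tau_k(a_k)\bigr).
\]
The first $k$ players can run any protocol for $F^\ell$, so
$\Dbar(F')\le\Dbar(F)$. In a protocol for $F'$ of cost less than
$D(f)$, the behavior of player $k+1$ is constant on some product
$A_1\times\cdots\times A_k$ with $|A_p|=s$. Fix tables that map each
$A_p$ onto the $p$th domain, and fix a preimage in $A_p$ for each value.
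The first $k$ players could then compute $F$ alone at a cost less than
$D(f)$, again a contradiction.

The last claim follows on applying this to the functions of
Theorem~\ref{thm:fknn}.
\end{proof}

Applied to $f_n$, the theorem gives total functions with $D\ge n$ and
$\Dbar\le3\log(n+1)+3$, without the use of Theorem~\ref{thm:corners}.
But the inputs of these functions are enormously long, so they do not
contradict \eqref{eq:ds}. For total functions, that is the content of
Theorem~\ref{thm:three}.

\section{Concluding Remarks}

A hash is cheap whenever the receiver's list is short, and in the worst
case a count can keep the list short. The count may be as expensive as
a whole instance, but one count serves all the instances together. This
is enough to make the amortized complexity exponentially smaller than
the complexity of one instance, both for partial functions of two
players and for total functions of three. We do not know whether the
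remaining $O(\log n)$ bits per instance are necessary for $f_n$ or
$g_n$, or whether \eqref{eq:ds} holds for total functions of two
players.

\end{document}
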